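\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}

\title{How Hard Is It to Refute Diminishing Returns?\\ An Exponential Lower Bound for Testing Submodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Seshadhri and Vondr\'ak asked whether $\mathrm{poly}(n/\e)$ queries suffice to distinguish a submodular function of $n$ goods from one that must be changed on an $\e$ fraction of bundles to become submodular. We show that they do not. For a polynomially small $\e$, every tester needs $2^{\Omega(\sqrt{n\log n})}$ queries, which matches the known upper bound up to a polylogarithmic factor in the exponent. For every constant $\e<1$, every tester needs $2^{n^{\Omega(1)}}$ queries. Both bounds allow adaptivity and two-sided error. The proof evaluates submodularity by its approximate fit to synthetic data from a constrained eligible set, which resembles the restrictiveness approach of Fudenberg, Gao and Liang.
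\end{abstract}

\section{Introduction}

If a valuation is badly inconsistent with diminishing marginal returns, can an analyst find this out by asking about a few well-chosen bundles? This paper shows that in general she cannot, even when no valuation with diminishing returns agrees with the true one on more than one percent of the bundles.

The question is known as \emph{testing submodularity}. An algorithm may query a function $f:\{0,1\}^n\to\R$. It must accept if $f$ is submodular, and reject if $f$ disagrees with every submodular function on at least an $\e$ fraction of its domain. \citet{SV} gave a tester with $(1/\e)^{O(\sqrt n\log n)}$ queries and asked whether polynomially many suffice. To our knowledge the best previous lower bound is $\Omega(n)$, due to \citet{BBM}.

Our approach resembles that of \citet{FGL}. They measure the \emph{restrictiveness} of a theory by drawing synthetic data from a set defined by background constraints, and recording how far these data are from the theory. They stress that this distance carries information that the share of exact fits does not. Our hard instances show a similar distinction. We design background constraints under which exact fit is decided by the signs of exponentially many hidden numbers, while a single wrong sign already produces a large approximation error. A tester must then search for that sign. This gives two results.

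\smallskip
\textbf{Result 1: Polynomially Small Distance.} There is a constant $C$ such that testing with $\e=n^{-C}$ takes $2^{\Omega(\sqrt{n\log n})}$ queries (Theorem \ref{thm:small}). Together with the tester of Seshadhri and Vondr\'ak, this shows that the query complexity at this distance is $2^{\widetilde\Theta(\sqrt n)}$.

\smallskip
\textbf{Result 2: Constant Distance.} There is a constant $c>0$ such that, for every fixed $\e<1$ and all large $n$, testing takes at least $2^{n^c}$ queries (Theorem \ref{thm:const}). The additional step is a general one: adding up polynomially many copies of a function, on disjoint sets of goods, raises its distance from submodularity from $1/\mathrm{poly}(n)$ to $1-o(1)$.

\section{Example}

A small example shows what the construction has to achieve. Let the eligible data sets be the lists
\[
(u_0,\;u_1,\;u_0+2u_1,\;u_0+3u_1,\;\dots,\;u_0+(M-1)u_1),\qquad u\in[-1,1]^2 .
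\]
Model A consists of all lists of $M$ nonnegative numbers. Model B consists of the lists of the displayed form with $u_0,u_1\ge0$. The two models fit exactly the same eligible data sets, but their approximate fit is very different. At $u=(-0.01,1)$, Model A can be satisfied by changing one entry. Model B requires changing at least $M-1$ entries, because two distinct lists of the displayed form agree in at most one place.

Submodularity is a system of inequalities, so it resembles Model A. We will make it behave like Model B, with exponentially many hidden numbers in place of two. The reason inequalities can enforce equations is simple. The marginal value of a good is nonincreasing in the bundle. If it takes the same value at some smaller bundle and at some larger bundle, then it is determined in between. We arrange for those two bundles to be typical ones, which a small repair is unlikely to touch.

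\section{Our Methodology}

\subsection{Setup}

A \emph{bundle} is a point $x\in\{0,1\}^n$, and $|x|$ is its number of goods. For $f:\{0,1\}^n\to\R$, let $\partial_if(x)$ be the value of $f$ with $x_i$ set to $1$ minus its value with $x_i$ set to $0$. The function $f$ is \emph{submodular} if $\partial_i\partial_jf\le0$ everywhere for all $i\ne j$. Write $\cS$ for the set of submodular functions, and $[t]=\{1,\dots,t\}$.

\subsection{Measures}

The \emph{discrepancy} $d(f,f')$ is the fraction of bundles on which $f$ and $f'$ differ. Let $d(\cS,f)=\min_{f'\in\cS}d(f',f)$. We call $f$ \emph{$\e$-far} if $d(\cS,f)\ge\e$.

\begin{definition}[\citealp{FGL}]
Let $\mathcal F$ be a set of eligible functions and let $f_{\rm base}\in\cS$ be a baseline. The \emph{restrictiveness} of $\cS$ is
\[
r(\cS,\mathcal F)=\frac{\E\,d(\cS,f)}{\E\,d(f_{\rm base},f)},\qquad f\text{ uniform on }\mathcal F .
\]
\end{definition}

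With our discrepancy the denominator is at most one, so $r\ge\E\,d(\cS,f)$.

\begin{definition}
An \emph{$\e$-tester} is a randomized algorithm that adaptively queries values of $f$. It accepts every submodular $f$ with probability at least $2/3$, and rejects every $\e$-far $f$ with probability at least $2/3$. Let $q(n,\e)$ be the least worst-case number of queries of such an algorithm.
\end{definition}

Adding a good on which $f$ does not depend leaves $d(\cS,f)$ unchanged, so $q(n,\e)$ is nondecreasing in $n$.

\subsection{Relationship to the Literature}

\citet{PRR} studied the testing of submodularity for two-dimensional arrays. The problem for set functions is due to \citet{SV}. They proved the upper bound quoted above, related the problem to the monotonicity of marginal values, and showed that functions can have fewer local violations than their distance would suggest. \citet{BBM} obtained their linear lower bound from communication complexity. Monotonicity of real-valued functions can be tested with $O(n/\e)$ queries \citep{CS}, so our results separate the two properties exponentially. The picture is different when bounded functions are compared in an $\ell_p$ norm, where efficient testers exist \citep{FV,BB}. Our results concern the original problem, in which disagreements are counted.

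From \citet{FGL} we take the definition of restrictiveness and its terminology. They too use constrained synthetic data, and they contrast approximate fit with the exact-fit measure of \citet{Selten}. They do not consider testing, and we use none of their theorems. \citet{BH} also use synthetic labels to study submodular functions. They show that these functions can fit arbitrary labels on a superpolynomial family of bundles, which makes them hard to learn.

Several of our tools are classical. The hidden numbers are stored in a tensor power of a Reed--Solomon-type code. \citet{BHR} showed that codes defined by local constraints can be hard to test. Recovering a value from typical points is the self-correction idea of \citet{BLR}. Proposition \ref{prop:amp} uses Sperner's theorem as in \citet{Erdos}, and Proposition \ref{prop:search} is a standard argument from adaptive sensing \citep{ACD}. What is new is the enforcement of a code by submodularity alone, and the amplification of distance by direct sums.

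\section{An Eligible Set with All-or-Nothing Fit}\label{sec:construct}

Call a family $(f_u)_{u\in\R^N}$ \emph{affine} if $u\mapsto f_u(x)$ is affine for every bundle $x$.

\begin{proposition}\label{prop:main}
There is an absolute constant $C$ with the following property. For every integer $t\ge2$ and $N=t^t$, there is an affine family $(f_u)_{u\in\R^N}$ on $n_t\le Ct^2\log t$ goods such that, for all $u\in[-1,1]^N$:
\begin{enumerate}
\item[(a)] if $u\ge0$, then $f_u$ is submodular and nondecreasing, and it vanishes at the empty bundle;
\item[(b)] if some coordinate of $u$ is negative, then $d(\cS,f_u)\ge t^{-C}$.
\end{enumerate}
\end{proposition}

Our eligible set is $\mathcal F=\{f_u:u\in[-1,1]^N\}$, and the baseline is $f_0$. The rest of this section defines the family. The proof is in Appendix \ref{app:main}.

\subsection{The Code}

Let $M=2^\ell$ satisfy $4t^2\le M<8t^2$. For $0\le j<t$ and $0\le k<M$, put
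\[
\omega_j(k)=\begin{cases}\ind\{k=j\}&\text{if }k<t,\\[2pt] \binom kj&\text{if }k\ge t.\end{cases}
\]
Index the coordinates of $u$ by $\tau\in\{0,\dots,t-1\}^t$. A \emph{class} is a vector $p\in\{0,\dots,M-1\}^t$. Define
\[
H(p)=\sum_\tau u_\tau\prod_{s=1}^t\omega_{\tau_s}(p_s).
\]
Then $H(\tau)=u_\tau$, and $H\ge0$ whenever $u\ge0$.

Write $p^{s\leftarrow k}$ for $p$ with its $s$-th entry replaced by $k$. Let $\Lambda$ be twice the maximum of $|H(p)|$ over all $p$ and all $u\in[-1,1]^N$. For $s\in[t]$, $0\le j<t$ and $0\le k<M$, define
\[
Q_{s,j,k}(p)=\sum_{i=0}^{t-1-j}\binom ki H(p^{s\leftarrow i+j}),\qquad O_{s,k}(p)=\Lambda\,\ind\{p_s\ne k\}.
\]
The \emph{registers} are the symbols $0$, $H$, $Q_{s,j,k}$ and $O_{s,k}$. Each stands for a function of $p$ that is affine in $u$. We use $Q_{s,t,k}$ as another name for the register $0$. We use $R_{s,k}$ as another name for $Q_{s,k,0}$ if $k<t$, and for $Q_{s,0,k}$ if $k\ge t$. Pascal's rule and the definition of $\omega$ give
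\begin{equation}\label{eq:pascal}
Q_{s,j,k+1}=Q_{s,j,k}+Q_{s,j+1,k},\qquad R_{s,k}(p)=H(p^{s\leftarrow k}).
\end{equation}

\subsection{The Constraints}

A \emph{constraint} $w$ consists of four registers $(A^w_{00},A^w_{10},A^w_{01},A^w_{11})$ and a set $J(w)\subseteq[t]$. Its \emph{slack} is
\[
\sigma_w=A^w_{10}+A^w_{01}-A^w_{00}-A^w_{11}.
\]
We use the following constraints, for all $s$, $j$ and $k$ in the ranges above (with $k<M-1$ in type 2).

\begin{center}\small
\begin{tabular}{cll}
\toprule
Type & $(A_{00},A_{10},A_{01},A_{11})$ & $J$\\
\midrule
1 & $(0,H,0,0)$ & $\emptyset$\\
2 & $(0,Q_{s,j,k},Q_{s,j+1,k},Q_{s,j,k+1})$ and $(Q_{s,j,k},0,Q_{s,j,k+1},Q_{s,j+1,k})$ & $\emptyset$\\
3 & $(H,R_{s,k},O_{s,k},0)$ and $(R_{s,k},H,O_{s,k},0)$ & $\emptyset$\\
4 & $(0,O_{s,k},0,O_{s,k})$ & $[t]\setminus\{s\}$\\
5 & $(0,R_{s,k},0,R_{s,k})$ and $(R_{s,k},0,R_{s,k},0)$ & $\{s\}$\\
\bottomrule
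\end{tabular}
\end{center}

Let $u\in[-1,1]^N$. The slack of type 1 is $H$. The slacks of types 2, 4 and 5 are identically zero. The slacks of type 3 are nonnegative, and they vanish when $p_s=k$. In every case, $A^w_{1b}-A^w_{0b}$ does not depend on $p_s$ for $s\in J(w)$ and $b\in\{0,1\}$.

There are $O(t^4)$ registers and constraints. Give them binary labels of length $O(\log t)$, and give the all-zero constraint label to type 1. Spare register labels stand for the zero function. Spare constraint labels stand for $(0,0,0,0)$ with $J=\emptyset$.

\subsection{The Valuations}

A bundle is a pair $(z,x)$. The \emph{control} part $z=(m,v,w,a,b)$ has five \emph{fields}: a mode bit $m$, a register label $v$, a constraint label $w$, and two bits $a$ and $b$. It has $\kappa=O(\log t)$ coordinates in all.

The \emph{tag} part $x$ consists of disjoint groups $G(D,s,\rho)$ of $t$ coordinates each. There is one group for every field $D$, every $s\in[t]$ and every $\rho\in[\ell]$. Thus $n_t=\kappa+5t^2\ell$. The class $p(x)$ is defined by letting the $\rho$-th binary digit of $p_s(x)$ be the parity of $x$ on $\bigcup_DG(D,s,\rho)$. All classes contain the same number of tags. Set
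\[
h_u(z,x)=\begin{cases}\text{the register $A^w_{ab}$, evaluated at $p(x)$}&\text{if }m=0,\\ \text{the register labeled $v$, evaluated at $p(x)$}&\text{if }m=1.\end{cases}
\]

For each field $D$ we define a set $J_D(z)\subseteq[t]$ that does not depend on the field $D$ of $z$. First, $J_m(z)=[t]$ if $v$ is the label of $A^w_{ab}$, and $J_m(z)=\emptyset$ otherwise. The other four sets are as follows.
\begin{center}
\begin{tabular}{ccccc}
\toprule
 & $J_v$ & $J_w$ & $J_a$ & $J_b$\\
\midrule
$m=0$ & $[t]$ & $\emptyset$ & $J(w)$ & $\emptyset$\\
$m=1$ & $\emptyset$ & $[t]$ & $[t]$ & $[t]$\\
\bottomrule
\end{tabular}
\end{center}
These sets record where the marginal values of $h_u$ are flat:
\begin{equation}\label{eq:flat}
\text{if $c$ is a coordinate of field $D$ and $s\in J_D(z)$, then $\partial_ch_u(z,x)$ does not depend on $p_s(x)$.}
\end{equation}
For $D=a$ and $m=0$, this is the property of the constraints noted above. In all other cases with $J_D(z)\ne\emptyset$, the marginal value is zero.

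Finally we add a fixed function that gives room to every submodular inequality except those we want to use. Let $z_D$ denote the field $D$ of $z$. For a tag coordinate $i\in G(D,s,\rho)$, put
\[
\lambda_i(z)=2\kappa\,(|z|-|z_D|)+|z_D|\,\ind\{s\notin J_D(z)\}.
\]
Define $f_u=g+h_u$, where
\begin{equation}\label{eq:g}
g(z,x)=B_3(|z|+|x|)-B_1\sum_i\lambda_i(z)x_i-B_2\left[\binom{|x|}2+\binom{|z|}2-ab(1-m)\right].
\end{equation}
The constants $B_1,B_2,B_3$ do not depend on $u$ and are chosen in Appendix \ref{app:main}.

In mode 0, the square spanned by $a$ and $b$ checks the constraint $w$. Mode 1 connects the different appearances of each register. We will see that a repair of $f_u$ that changes few values has to respect these connections in every class. It must then change $H$ by a codeword, and a nonzero codeword has large support.

\section{Amplifying Restrictiveness}

For $f$ on $n$ goods, define $f^{\oplus K}(x^1,\dots,x^K)=\sum_{k=1}^Kf(x^k)$, a function of $Kn$ goods. It is submodular if $f$ is.

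\begin{proposition}\label{prop:amp}
Let $f:\{0,1\}^n\to\R$ be $\e$-far, with $\e>0$. For every integer $\nu\ge2$,
\[
d\big(\cS,f^{\oplus\nu^5}\big)\ \ge\ 1-\frac{4n}{\e\sqrt\nu}.
\]
\end{proposition}

The proof is in Appendix \ref{app:amp}. The idea is that a repair must intervene in every copy, so the set of bundles it leaves alone has a large boundary. But the repair itself must be submodular across copies, and the zero set of such a function has a small boundary.

Apply Proposition \ref{prop:amp} to the family of Proposition \ref{prop:main}, with $\nu$ a large enough power of $t$. The result is an eligible set on $\mathrm{poly}(t)$ goods on which submodularity has restrictiveness $1-o(1)$. Moreover, each member is either fit exactly or missed on a $1-o(1)$ fraction of the bundles.

\section{Application: Testing Submodularity}

\subsection{Setting}

Each query to an affine family reveals one linear function of $u$. We compare two sources of synthetic data. In the first, the coordinates of $u$ are independent and close to $1/2$. In the second, one randomly chosen coordinate is close to $-1/2$ instead. Submodularity typically fits the first source exactly and the second poorly, but few queries cannot tell them apart.

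\begin{proposition}\label{prop:search}
Let $(f_u)_{u\in\R^N}$ be an affine family. Suppose an algorithm accepts $f_u$ with probability at least $2/3$ for all $u\in[0,1]^N$. Suppose it rejects $f_u$ with probability at least $2/3$ for all other $u\in[-1,1]^N$. Then its worst-case number of queries is at least $N/(32\ln(100N))$.
\end{proposition}

\subsection{Results}

\begin{theorem}\label{thm:small}
There are absolute constants $c,C>0$ such that, for all sufficiently large $n$ and all $0<\e\le n^{-C}$,
\[
q(n,\e)\ge2^{c\sqrt{n\log n}} .
\]
\end{theorem}

\begin{theorem}\label{thm:const}
There is an absolute constant $c>0$ such that, for every $\e\in(0,1)$ and all sufficiently large $n$,
\[
q(n,\e)\ge2^{n^c}.
\]
\end{theorem}

The proofs are in Appendix \ref{app:test}. At $\e=n^{-C}$, the upper bound of \citet{SV} is $2^{O(\sqrt n\log^2n)}$. So Theorem \ref{thm:small} determines the exponent up to a factor $O(\log^{3/2}n)$.

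\subsection{Robustness}

\paragraph{Monotone valuations.} By Proposition \ref{prop:main}(a), both theorems hold for testers that only have to accept nondecreasing submodular functions that vanish at the empty bundle.

\paragraph{Integer values.} The theorems do not rely on real-number precision. The constants in \eqref{eq:g} can be taken to be integers, and then $f_u$ has integer values of $\mathrm{poly}(n)$ bits for $u\in\{-1,0,1\}^N$. Following \citet{BBM}, give two players vectors $\alpha,\beta\in\{0,1\}^N$ and set $u=\ind-\alpha-\beta$. Then $u\ge0$ exactly when their supports are disjoint. By affinity, the players can answer a query by exchanging $\mathrm{poly}(n)$ bits. Deciding disjointness with bounded error requires $\Omega(N)$ bits \citep{KS}. Hence a tester needs $N/\mathrm{poly}(n)$ queries even on these integer-valued functions.

\section{Conclusion}

A theory can be very restrictive and still be very hard to refute. Diminishing marginal returns is an example: it can fail on nearly all of a data set, in the sense that nearly every observation must be altered to restore it, while no polynomial number of observations reveals the failure. In particular, submodularity has no tester with $\mathrm{poly}(n/\e)$ queries, and no polynomial tester for any fixed $\e<1$.

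One quantitative question remains. The exponent $c$ in Theorem \ref{thm:const} is small, and we have not tried to optimize it. We do not know whether the rate $2^{\widetilde\Theta(\sqrt n)}$ also holds at constant distance.

\begin{thebibliography}{99}\small
\bibitem[Arias-Castro et al.(2013)]{ACD} Arias-Castro, E., E. Cand\`es, and M. Davenport (2013): ``On the Fundamental Limits of Adaptive Sensing,'' \emph{IEEE Transactions on Information Theory}, 59, 472--481.
\bibitem[Balcan and Harvey(2018)]{BH} Balcan, M.-F. and N. Harvey (2018): ``Submodular Functions: Learnability, Structure, and Optimization,'' \emph{SIAM Journal on Computing}, 47, 703--754.
\bibitem[Ben-Sasson et al.(2005)]{BHR} Ben-Sasson, E., P. Harsha, and S. Raskhodnikova (2005): ``Some 3CNF Properties Are Hard to Test,'' \emph{SIAM Journal on Computing}, 35, 1--21.
\bibitem[Blais and Bommireddi(2017)]{BB} Blais, E. and A. Bommireddi (2017): ``Testing Submodularity and Other Properties of Valuation Functions,'' \emph{Innovations in Theoretical Computer Science}.
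\bibitem[Blais et al.(2012)]{BBM} Blais, E., J. Brody, and K. Matulef (2012): ``Property Testing Lower Bounds via Communication Complexity,'' \emph{Computational Complexity}, 21, 311--358.
\bibitem[Blum et al.(1993)]{BLR} Blum, M., M. Luby, and R. Rubinfeld (1993): ``Self-Testing/Correcting with Applications to Numerical Problems,'' \emph{Journal of Computer and System Sciences}, 47, 549--595.
\bibitem[Chakrabarty and Seshadhri(2013)]{CS} Chakrabarty, D. and C. Seshadhri (2013): ``Optimal Bounds for Monotonicity and Lipschitz Testing over Hypercubes and Hypergrids,'' \emph{ACM Symposium on Theory of Computing}.
\bibitem[Erd\H{o}s(1945)]{Erdos} Erd\H{o}s, P. (1945): ``On a Lemma of Littlewood and Offord,'' \emph{Bulletin of the American Mathematical Society}, 51, 898--902.
\bibitem[Feldman and Vondr\'ak(2016)]{FV} Feldman, V. and J. Vondr\'ak (2016): ``Optimal Bounds on Approximation of Submodular and XOS Functions by Juntas,'' \emph{SIAM Journal on Computing}, 45, 1129--1170.
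\bibitem[Fudenberg et al.(2020)]{FGL} Fudenberg, D., W. Gao, and A. Liang (2020): ``How Flexible is that Functional Form? Quantifying the Restrictiveness of Theories,'' arXiv:2007.09213.
\bibitem[Kalyanasundaram and Schnitger(1992)]{KS} Kalyanasundaram, B. and G. Schnitger (1992): ``The Probabilistic Communication Complexity of Set Intersection,'' \emph{SIAM Journal on Discrete Mathematics}, 5, 545--557.
\bibitem[Parnas et al.(2003)]{PRR} Parnas, M., D. Ron, and R. Rubinfeld (2003): ``On Testing Convexity and Submodularity,'' \emph{SIAM Journal on Computing}, 32, 1158--1184.
\bibitem[Selten(1991)]{Selten} Selten, R. (1991): ``Properties of a Measure of Predictive Success,'' \emph{Mathematical Social Sciences}, 21, 153--167.
\bibitem[Seshadhri and Vondr\'ak(2014)]{SV} Seshadhri, C. and J. Vondr\'ak (2014): ``Is Submodularity Testable?'' \emph{Algorithmica}, 69, 1--25.
\end{thebibliography}

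\appendix

\section{Proof of Proposition \ref{prop:main}}\label{app:main}

\subsection{The Tight Inequalities and Part (a)}

Let $B$ be the maximum of $|h_u|$ over all bundles and all $u\in[-1,1]^N$. Every mixed difference of $h_u$ is at most $4B$ in absolute value. Also $0\le\lambda_i\le3\kappa^2$. Set
\[
B_1=4B,\qquad B_2=4B+4B_1\cdot5t^2\ell\cdot3\kappa^2 .
\]

\begin{lemma}\label{lem:tight}
Let $u\in[-1,1]^N$.
\begin{enumerate}
\item[(i)] If $c$ is a coordinate of field $D$, $i\in G(D,s,\rho)$ and $s\in J_D(z)$, then $\partial_c\partial_if_u(z,x)=0$.
\item[(ii)] If $m=0$, then $\partial_a\partial_bf_u(z,x)=-\sigma_w(p(x))$.
\item[(iii)] All other mixed differences of $f_u$ are nonpositive.
\end{enumerate}
\end{lemma}

\begin{proof}
For two tag coordinates, the mixed difference of $g$ is $-B_2\le-4B$.

For a control coordinate $c$ and a tag coordinate $i\in G(D,s,\rho)$, the mixed difference of $g$ is $-B_1\partial_c\lambda_i$. If $c$ is outside field $D$, then $\partial_c\lambda_i\ge2\kappa-\kappa\ge1$. If $c$ is in field $D$, then $\partial_c\lambda_i=\ind\{s\notin J_D(z)\}$, because $J_D$ does not depend on that field. So the mixed difference of $g$ is at most $-4B$ except in case (i), where it is zero. In case (i) the mixed difference of $h_u$ is also zero, by \eqref{eq:flat}, since flipping $x_i$ changes only $p_s$.

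For two control coordinates, the bracket in \eqref{eq:g} has mixed difference at least $1$, except for the pair $(a,b)$ at $m=0$, where it is $0$. Outside that case, the choice of $B_2$ makes the mixed difference of $g$ at most $-4B$. At $m=0$, the term $|z_D|\,\ind\{s\notin J_D(z)\}$ equals $0$ for $D\in\{m,v\}$. It equals $|w|$ for $D=w$, $a\,\ind\{s\notin J(w)\}$ for $D=a$, and $b$ for $D=b$. None of these involves both $a$ and $b$, and the rest of $\lambda_i$ is linear. Hence $\partial_a\partial_bg=0$ at $m=0$, while $\partial_a\partial_bh_u=-\sigma_w$.
\end{proof}

If $u\in[0,1]^N$, all slacks are nonnegative, so $f_u$ is submodular. Choose $B_3$ large enough that every eligible $f_u$ is nondecreasing; this does not affect mixed differences. At the empty bundle, $g=0$, and $h_u$ is the register $A_{00}=0$ of the type 1 constraint. This proves (a).

\subsection{Determining a Marginal Value on Every Class}

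A single class contains only an $M^{-t}$ fraction of the tags. The next lemma shows that a monotone function that is usually zero is nevertheless usually zero on every class.

\begin{lemma}\label{lem:pin}
Fix a field $D$ and $s_0\in[t]$. Let $\varphi$ be a function of the tag that is nonincreasing in each coordinate of each group $G(D,s,\rho)$ with $s\ne s_0$. Then, for uniform $x$ and every class $p$,
\[
\PP\big(\varphi(x)\ne0\mid p(x)=p\big)\le2\sqrt{M^3\,\PP(\varphi(x)\ne0)} .
\]
\end{lemma}

\begin{proof}
Draw $x$ uniformly from class $p$. In each of the $(t-1)\ell$ groups $G$ named in the lemma, choose a coordinate $i_G$ uniformly at random and set it to $1$. Call the result $x^+$. Then $\varphi(x)<0$ implies $\varphi(x^+)<0$.

Each parity condition with $s\ne s_0$ involves exactly one chosen coordinate, and that coordinate appears in no other condition. So, given the choices, the remaining coordinates of $x$ are uniform subject only to the value of $p_{s_0}$. The density of $x^+$ with respect to the uniform distribution, evaluated at $y$, is therefore $M\ind\{p_{s_0}(y)=p_{s_0}\}\prod_G2y_{i_G}$. Averaging over the choices gives the density
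\[
M\,\ind\{p_{s_0}(y)=p_{s_0}\}\prod_G\frac{2|y_G|}{t}.
\]
Under uniform $y$, the factors are independent and $\E(2|y_G|/t)^2=1+1/t$. So the density has second moment
\[
M(1+1/t)^{(t-1)\ell}\le Me^\ell\le M^3 .
\]
By Cauchy--Schwarz, $\PP(\varphi(x^+)<0)\le\sqrt{M^3\,\PP(\varphi\ne0)}$. The event $\varphi(x)>0$ is bounded in the same way, setting the chosen coordinates to $0$.
\end{proof}

\subsection{Part (b)}

Put
\[
\e_t=\frac1{(16\,tM\kappa2^\kappa)^2\,M^3\,2^\kappa}.
\]
Since $M<8t^2$ and $\kappa=O(\log t)$, we have $\e_t\ge t^{-C}$ for an absolute constant $C$. Let $u\in[-1,1]^N$. Suppose that $f_u+\delta$ is submodular and that $\delta$ is nonzero on at most an $\e_t$ fraction of the bundles. We will show that $u\ge0$.

By Lemma \ref{lem:tight}, $\delta$ has two properties.
\begin{enumerate}
\item[(P1)] If $c$ is in field $D$ and $s\in J_D(z)$, then $x\mapsto\partial_c\delta(z,x)$ is nonincreasing in each coordinate of each group $G(D,s,\rho)$.
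\item[(P2)] If $m=0$, then $\partial_a\partial_b\delta(z,x)\le\sigma_w(p(x))$.
\end{enumerate}

\paragraph{Step 1: Most tags in every class are clean.}
Consider the edge of the control cube at $z$ in direction $c$, where $c$ is in field $D$. Call it \emph{anchored} if $J_D(z)$ omits at most one element of $[t]$. Call a tag $x$ \emph{clean} if $\partial_c\delta(z,x)=0$ for every anchored edge.

For any one edge, $\PP_x(\partial_c\delta(z,x)\ne0)\le2^\kappa\e_t$. There are at most $\kappa2^\kappa$ edges. By (P1) and Lemma \ref{lem:pin}, every class $p$ satisfies
\begin{equation}\label{eq:gamma}
\PP\big(x\text{ is not clean}\mid p(x)=p\big)\le2\kappa2^\kappa\sqrt{M^32^\kappa\e_t}=\frac1{8tM}=:\gamma .
\end{equation}

\paragraph{Step 2: At clean tags the repair obeys the constraints.}
For a register $A$ with label $v(A)$, define, for every tag $x$,
\[
\delta_A(x)=\delta\big((1,v(A),0,0,0),x\big),\qquad \Delta_A(x)=\delta_A(x)-\delta_0(x).
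\]
In particular $\Delta_0=0$. If $x$ is clean, then for all $v,w,a,b$,
\begin{equation}\label{eq:wire}
\delta\big((0,v,w,a,b),x\big)=\delta_0(x)+\Delta_{A^w_{ab}}(x).
\end{equation}
To see this, first change $v$ to the label of $A^w_{ab}$, then change the mode to $1$, and then change $w$, $a$ and $b$ to zero. Every edge on this path is anchored.

Combining \eqref{eq:wire} with (P2), at a clean $x$ every constraint satisfies
\begin{equation}\label{eq:slack}
\sigma_w(p(x))+\Delta_{A^w_{10}}(x)+\Delta_{A^w_{01}}(x)-\Delta_{A^w_{00}}(x)-\Delta_{A^w_{11}}(x)\ge0 .
\end{equation}
We draw four conclusions at clean tags.
\begin{enumerate}
\item[(C1)] $H(p(x))+\Delta_H(x)\ge0$. This is \eqref{eq:slack} for type 1.

\item[(C2)] For $k\ge t$, $\Delta_{R_{s,k}}(x)=\sum_{j<t}\binom kj\Delta_{R_{s,j}}(x)$. The two constraints of type 2 have zero slack and opposite signs, so $\Delta_{Q_{s,j,k+1}}=\Delta_{Q_{s,j,k}}+\Delta_{Q_{s,j+1,k}}$. Since $\Delta_{Q_{s,t,k}}=0$, induction on $k$ gives $\Delta_{Q_{s,j,k}}=\sum_{i=0}^{t-1-j}\binom ki\Delta_{Q_{s,i+j,0}}$. Now take $j=0$.

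\item[(C3)] If $p_s(x)=k$, then $\Delta_H(x)=\Delta_{R_{s,k}}(x)$. The $a$-edges of a type 4 constraint are anchored, so \eqref{eq:wire} gives $\Delta_{O_{s,k}}(x)=0$. Both slacks of type 3 vanish when $p_s=k$, so \eqref{eq:slack} gives both inequalities.

\item[(C4)] If $x$ and $x'$ are clean and differ in one coordinate of a group $G(a,s,\rho)$, then $\Delta_{R_{s,k}}(x)=\Delta_{R_{s,k}}(x')$ for all $k$. For the two constraints of type 5, \eqref{eq:wire} shows that $\partial_a\delta$ equals $\Delta_{R_{s,k}}$ and $-\Delta_{R_{s,k}}$, respectively, at both tags. By (P1), neither increases when that coordinate goes from $0$ to $1$.
\end{enumerate}

\paragraph{Step 3: One entry of the class at a time.}
Let $\pi(p)=\PP(\Delta_H(x)\ne0\mid p(x)=p)$ and $\theta=1-1/(2t)$. We claim that, for every $p$ and $s$,
\begin{equation}\label{eq:step}
\pi(p)\le\frac1{\theta M}\sum_{k=0}^{M-1}\pi(p^{s\leftarrow k})+M\gamma .
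\end{equation}

Fix one coordinate in each group $G(a,s,\rho)$, $\rho\in[\ell]$. Draw $x$ uniformly from class $p$, and consider the subcube through $x$ spanned by these $\ell$ coordinates. For each $k$ it contains exactly one tag $x^{(k)}$ of class $p^{s\leftarrow k}$. This tag is obtained from $x$ by flipping a fixed set of coordinates, so it is uniform in its class. By \eqref{eq:gamma}, all $M$ tags are clean except with probability at most $M\gamma$.

Suppose they are all clean, and put $y_k=\Delta_H(x^{(k)})$. By (C3) and (C4),
\[
y_k=\Delta_{R_{s,k}}(x^{(k)})=\Delta_{R_{s,k}}(x).
\]
By (C2), $y_k=\sum_{j<t}\binom kjy_j$ for $k\ge t$. If $\Delta_H(x)\ne0$, then some $y_k$ is nonzero, and hence $(y_0,\dots,y_{t-1})\ne0$. The polynomials $k\mapsto\binom kj$ have distinct degrees, so $\sum_{j<t}\binom kjy_j$ is a nonzero polynomial in $k$ of degree less than $t$. Thus fewer than $2t$ of the numbers $y_0,\dots,y_{M-1}$ are zero. Since $M\ge4t^2$, at least $\theta M$ of them are nonzero. Taking expectations proves \eqref{eq:step}.

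\paragraph{Step 4: Finishing the proof.}
Apply \eqref{eq:step} successively for $s=1,\dots,t$, and use $\theta^t\ge1/2$. For every class $p$,
\[
\pi(p)\le2\big(\PP_x(\Delta_H(x)\ne0)+tM\gamma\big)\le2\cdot2^\kappa\e_t+\tfrac14\le\tfrac12 .
\]
Now take $p=\tau\in\{0,\dots,t-1\}^t$. Since $\pi(\tau)+\gamma<1$, class $\tau$ contains a clean tag $x$ with $\Delta_H(x)=0$. By (C1), $u_\tau=H(\tau)\ge0$. This holds for every $\tau$, which proves (b). \qed

\section{Proof of Proposition \ref{prop:amp}}\label{app:amp}

Let $K=\nu^5$ and $F=f^{\oplus K}$, and suppose $F+\delta$ is submodular. Draw a bundle $x$ and a good $i$ independently and uniformly, and let $x\oplus i$ denote $x$ with coordinate $i$ flipped. Put
\[
\zeta=\PP(\delta(x)=0),\qquad \beta=\PP\big(\delta(x)=0,\ \delta(x\oplus i)\ne0\big).
\]
It suffices to show that $\zeta\e/n\le\beta\le4/\sqrt\nu$.

\paragraph{Lower bound on $\beta$.}
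Fix one copy, and fix all coordinates outside it. On the resulting $n$-dimensional cube, $F$ equals $f$ plus a constant. So $f+\delta$ is submodular there, and the zero set $Z$ of $\delta$ in this cube has density $\alpha\le1-\e$. Move from a uniform point to an independent uniform point by resampling the $n$ coordinates one at a time. With probability $\alpha(1-\alpha)$ the path starts in $Z$ and ends outside it, and then some step leaves $Z$. Each intermediate point is uniform, so
\[
\alpha\e\le\alpha(1-\alpha)\le\sum_{i\text{ in this copy}}\PP(x\in Z,\ x\oplus i\notin Z).
\]
Averaging over the copy and the outside coordinates gives $\beta\ge\zeta\e/n$.

\paragraph{Upper bound on $\beta$.}
Divide the copies into $\nu$ equal batches, each with $L=\nu^4n$ goods. Mixed differences of $F$ across copies vanish. So for a good $i$ in one batch, $\partial_i\delta$ is nonincreasing in the coordinates of the other batches.

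Draw $x$ uniformly, and draw a good $i_j$ uniformly from each batch $j$. Let $\mathcal C$ be the $\nu$-dimensional subcube through $x$ spanned by these goods. Call $\mathcal C$ \emph{regular} if, for every $j$, the sign of $\partial_{i_j}\delta$ (positive, negative or zero) is constant on $\mathcal C$.

Fix $j$, and condition on $i_j$ and on the coordinates of $x$ in batch $j$. Let $x^+$ and $x^-$ be $x$ with all the goods $i_{j'}$, $j'\ne j$, set to $1$ and to $0$, respectively. On the other batches $G$, the density of $x^+$ with respect to the uniform distribution is $\prod_G(2|y_G|/L)$. Its second moment is
\[
(1+1/L)^{\nu-1}\le1+2\nu/L .
\]
The density of $x^-$ has the same second moment. By Cauchy--Schwarz, each law is within total variation distance $\frac12\sqrt{2\nu/L}$ of uniform. So the two laws are within $\sqrt{2\nu/L}\le\sqrt2\,\nu^{-3/2}$ of each other.

By monotonicity, $\partial_{i_j}\delta(x^+)>0$ implies $\partial_{i_j}\delta(x^-)>0$. The probability that exactly one of these holds is thus the difference of their probabilities, which is at most $\sqrt2\,\nu^{-3/2}$. The same bound holds for the negative sign. If the signs at $x^+$ and $x^-$ agree, monotonicity makes the sign constant on $\mathcal C$. A union bound over $j$ gives
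\[
\PP(\mathcal C\text{ is not regular})\le2\sqrt2/\sqrt\nu\le3/\sqrt\nu .
\]

Now condition on a regular $\mathcal C$. Then $\delta$ is strictly monotone in some number $k$ of its directions and constant in the others. If $k=0$, no edge of $\mathcal C$ leaves the zero set. If $k\ge1$, reverse the directions in which $\delta$ decreases. On each face spanned by the $k$ directions, the zero set of $\delta$ is then an antichain. By Sperner's theorem its density is at most $\binom k{\lfloor k/2\rfloor}2^{-k}\le1/\sqrt k$. Given $\mathcal C$, the point $x$ is uniform on $\mathcal C$. So for a uniformly chosen $j$,
\[
\PP\big(\delta(x)=0,\ \delta(x\oplus i_j)\ne0\mid\mathcal C\big)\le\frac k\nu\cdot\frac1{\sqrt k}\le\frac1{\sqrt\nu}.
\]
Unconditionally, $i_j$ is a uniform good independent of $x$. Hence $\beta\le4/\sqrt\nu$. \qed

\section{Proofs of Proposition \ref{prop:search} and Theorems \ref{thm:small} and \ref{thm:const}}\label{app:test}

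\begin{proof}[Proof of Proposition \ref{prop:search}]
Let the algorithm make at most $q$ queries. We may assume $q\le N$. Put $\sigma^2=1/(8\ln(100N))$, and let $e_\tau$ be the $\tau$-th unit vector. Under $P_0$, let $u$ be Gaussian with mean $\frac12\ind$ and covariance $\sigma^2I$. Under $P_\tau$, let it have mean $\frac12\ind-e_\tau$ and the same covariance.

With probability at least $1-2Ne^{-1/(8\sigma^2)}=0.98$, every coordinate is within less than $1/2$ of its mean. On this event, $u\in[0,1]^N$ under $P_0$, while $u\in[-1,1]^N$ and $u_\tau<0$ under $P_\tau$. So for every $\tau$, the acceptance probabilities under $P_0$ and $P_\tau$ differ by at least $1/3-0.04>1/4$.

Fix the random coins of the algorithm. Each answer is a known affine function of $u$. After Gram--Schmidt orthogonalization, and after adding queries if necessary, we may assume that the algorithm observes $\langle\xi_1,u\rangle,\dots,\langle\xi_q,u\rangle$. Here the $\xi_j$ are orthonormal, and each $\xi_j$ is determined by the earlier answers. Given those answers, the $j$-th answer is Gaussian with variance $\sigma^2$. Its means under $P_0$ and $P_\tau$ differ by $\langle\xi_j,e_\tau\rangle$. By the chain rule, the Kullback--Leibler divergence between the laws of the transcripts is
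\[
\mathrm{KL}(P_0\,\|\,P_\tau)=\frac1{2\sigma^2}\,\E_{P_0}\sum_{j=1}^q\langle\xi_j,e_\tau\rangle^2 .
\]
Its average over $\tau$ is $q/(2\sigma^2N)$. By Pinsker's and Jensen's inequalities, the average total variation distance between the transcripts is at most $\sqrt{q/(4\sigma^2N)}$. This holds for every value of the coins, so $\sqrt{q/(4\sigma^2N)}\ge1/4$. Hence $q\ge\sigma^2N/4=N/(32\ln(100N))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $C$ be as in Proposition \ref{prop:main}, and let $t$ be the largest integer with $Ct^2\log t\le n$. Then $t=\Theta(\sqrt{n/\log n})$, and $t^{-C}\ge n^{-C}\ge\e$ for large $n$. Add irrelevant goods to the family of Proposition \ref{prop:main} until there are $n$. An $\e$-tester satisfies the hypothesis of Proposition \ref{prop:search} with $N=t^t$. Therefore
\[
q(n,\e)\ge\frac{t^t}{32\ln(100\,t^t)}=2^{\Omega(t\log t)}=2^{\Omega(\sqrt{n\log n})}. \qedhere
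\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:const}]
Take $t\ge\max\{2,1/(1-\e)\}$ and $\nu=\lceil(4n_t\,t^{C+1})^2\rceil$. The family $F_u=f_u^{\oplus\nu^5}$ is affine. It has $\nu^5n_t\le t^{C'}$ goods, for an absolute constant $C'$.

If $u\in[0,1]^N$, then $F_u$ is submodular. For all other $u\in[-1,1]^N$, Propositions \ref{prop:main} and \ref{prop:amp} give
\[
d(\cS,F_u)\ge1-\frac{4n_t\,t^C}{\sqrt\nu}\ge1-\frac1t\ge\e .
\]
Given a large $n$, choose $t=\lfloor n^{1/C'}\rfloor$ and add irrelevant goods. Proposition \ref{prop:search} yields
\[
q(n,\e)\ge\frac{t^t}{32\ln(100\,t^t)}\ge2^{2t}\ge2^{n^{1/C'}}. \qedhere
\]
\end{proof}

\end{document}
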